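\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{rmk}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\title{The critical exponent for classical solutions to a hypoelliptic Mean Field Games system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact growth threshold for classical solvability of the hypoelliptic Mean Field Games system with local couplings and a uniformly convex Hamiltonian. If the Hessian of the Hamiltonian has ellipticity ratio at most $K$ and the running cost grows at most like $m^\alpha$, the critical exponent is $\alpha_*=\frac{K}{2d(K-1)}$. For $\alpha<\alpha_*$ there is a unique classical solution, for large data and a local terminal cost of any growth. The same holds at $\alpha=\alpha_*$ for bounded terminal costs. For every $\alpha>\alpha_*$ and every $d\geq1$ we construct a smooth, strictly increasing coupling for which the density blows up and no classical solution exists. The results also hold for the non-degenerate system, whose critical exponent is $\frac{2K}{d(K-1)}$.
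\end{abstract}

\noindent\textbf{Keywords.} MFG, hypoelliptic, classical solutions, blow-up

\noindent\textbf{AMS subject classifications.} 35Q89 (Primary), 35H10, 35B65, 35B44 (Secondary)

\section*{Introduction}
We determine how fast the coupling may grow before classical solvability fails for the local, hypoelliptic Mean Field Games (MFG) system
\begin{equation}\label{MFG}
\begin{cases}
-\partial_tu-\Delta_vu+v\cdot D_xu+H(D_vu)=F(t,x,v,m)&\text{in }(0,T)\times\R^d\times\R^d,\\
\partial_tm-\Delta_vm-v\cdot D_xm-\dv_v(mH_p(D_vu))=0&\text{in }(0,T)\times\R^d\times\R^d,\\
u(T)=G(x,v,m(T)),\quad m(0)=m_0.
\end{cases}
\end{equation}
The Hamiltonian satisfies $\lambda I\le H_{pp}\le K\lambda I$. The costs $F$ and $G$ are nonnegative and nondecreasing in $m$, with $F\le C(1+m^\alpha)$, and $m_0$ is a probability density.

The system models a continuum of players who steer by choosing their acceleration, with noise acting on the velocity alone. The value function $u$ solves a Hamilton--Jacobi--Bellman (HJB) equation, and the density $m$ solves a Fokker--Planck (FP) equation. Monotone costs penalize crowding, so one might expect $m$ to stay bounded and the optimal feedback to be smooth.

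MFG originate in the work of Lasry and Lions \cite{LL} and of Huang, Malham\'e and Caines \cite{HMC}. For local couplings there is a general theory of weak solutions; see Porretta \cite{P} for non-degenerate diffusions, Cardaliaguet, Graber, Porretta and Tonon \cite{CGPT} for degenerate ones, and Griffin-Pickering and M\'esz\'aros \cite{GM} for first order kinetic systems. For \eqref{MFG}, Mimikos-Stamatopoulos \cite{MS} constructed weak solutions when $H$ is Lipschitz and renormalized solutions when $H$ grows quadratically. Camilli \cite{Ca} treated $H=|p|^2/2$ by the Hopf--Cole transformation. Ambrose, Griffin-Pickering and M\'esz\'aros \cite{AGM} obtained regular solutions of kinetic systems under a smallness condition on the data.

For large data, regularity has mainly been studied for the non-degenerate system on the torus. There the Hopf--Cole transformation gives smooth solutions for every $\alpha$ when $H$ is a multiple of $|p|^2$, as shown by Cardaliaguet, Lasry, Lions and Porretta \cite{CLLP}. For other Hamiltonians of quadratic growth, smoothness is known for $\alpha<2/d$ under a growth condition on $F$, and for $(d-2)\alpha<2$ when $F=F(m)$ behaves like a power; see Gomes, Pimentel and S\'anchez-Morgado \cite{GPS1,GPS2} and Cirant and Goffi \cite{CG}. The survey of Goffi \cite{Go} lists larger exponents, local terminal couplings and degenerate diffusions among the open problems.

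Our goal is to show that the threshold is set by the ellipticity ratio $K$. Let $Q=4d$ be the homogeneous dimension of the phase space, and put
\[
\gamma=\frac K{K-1},\qquad \mu=\frac{\gamma\lambda}2,\qquad \alpha_*=\frac{2\gamma}Q=\frac{K}{2d(K-1)} .
\]
The assumptions and the notion of classical solution are given in Section \ref{sec:ass}.

\begin{theorem}\label{thm:main}
Assume {\rm[H], [F], [G]} and {\rm[M]}. Suppose that $\alpha<\alpha_*$, or that $\alpha=\alpha_*$ and $G$ is bounded. Then \eqref{MFG} has a unique classical solution, and
\[
\sup_{t<T}\int m(t)^\gamma e^{\mu u(t)}\,dx\,dv<\infty .
\]
If $G\in C_b^2(\R^{2d})$ does not depend on $m$, then $u$, $D_vu$ and $m$ are bounded and continuous up to $t=T$.
\end{theorem}

The second result shows that the exponent cannot be raised.

\begin{theorem}\label{thm:blow}
Let $d\ge1$, $T>0$, $K>1$ and $\alpha>\alpha_*$, and let $m_0$ satisfy {\rm[M]}. There are a radial $H$ satisfying {\rm[H]} and an $F$ satisfying {\rm[F]}, strictly increasing in $m$, such that \eqref{MFG} with $G=0$ has no classical solution. It has a distributional solution with $m(F+|D_vu|^2)\in L^1$ which is smooth except at one interior point, where $m$ tends to $+\infty$.
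\end{theorem}

Thus, for bounded terminal costs, \eqref{MFG} is classically solvable for all admissible data if and only if $\alpha\le\alpha_*$. Since $\alpha_*\to\infty$ as $K\downarrow1$, the Hopf--Cole case is the limiting member of this family. For pure powers there is also a range that does not depend on $K$, and it contains every power when $d=1$.

\begin{theorem}\label{thm:power}
Assume {\rm[H], [G]} and {\rm[M]}, with $F=m^\alpha$, $G=G(m)$ and $D^2_{x,v}m_0\in L^1\cap L^\infty$. If $(2d-3)\alpha<1$, the conclusions of Theorem \ref{thm:main} hold.
\end{theorem}

The proofs remain valid when the variable $x$ is deleted and $Q$ is replaced by $d$. Hence Theorems \ref{thm:main} and \ref{thm:blow} hold for the non-degenerate system on $\R^d$, with
\[
\alpha_*=\frac{2K}{d(K-1)} .
\]
This exceeds $2/d$ for every $K$, and it exceeds $2/(d-2)$ when $K<d/2$. The coupling in Theorem \ref{thm:blow} depends on $(t,x,v)$, as the couplings in \cite{MS,P} may. We do not decide whether the pure power $F=m^\alpha$ can produce singularities outside the ranges of Theorems \ref{thm:main} and \ref{thm:power}.

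The proof of Theorem \ref{thm:main} starts from the fact that $\int m^\gamma e^{\mu u}$ is nonincreasing in time. The two equations diffuse in opposite time directions, so the terms containing $D_vm\cdot D_vu$ cancel in its derivative. For our values of $\gamma$ and $\mu$, the sign of what remains is exactly the interpolation inequality for smooth, strongly convex functions of Taylor, Hendrickx and Glineur \cite{THG}. This gives $F\in L^\infty+L^{1+\gamma/\alpha}$, which is subcritical for the HJB equation when $\alpha<\alpha_*$. We then obtain, in turn, a modulus of continuity for $u$, all $L^s$ bounds for $m$, and a bound for $D_vu$.

For Theorem \ref{thm:blow}, recall that when $H=a|p|^2/2$, lowering $u$ by $M$ on a small set multiplies the density there by about $e^{aM/2}$, and raising $u$ divides it by the same factor. We take a Hamiltonian for which $a$ alternates between values near $\lambda$ and near $K\lambda$ as $|p|$ grows. We raise $u$ at a scale where the players respond weakly, and lower it again at a smaller scale where they respond strongly. A cycle that shrinks the scale by a factor $r$ changes $u$ by a bounded amount and multiplies $m$ by nearly $r^{-Q/\gamma}$. Infinitely many nested cycles produce the singularity.

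\subsection*{Organization of the Paper}
Section \ref{sec:ass} contains the assumptions and definitions. Theorems \ref{thm:main} and \ref{thm:power} are proved in Section \ref{sec:wp}, and Theorem \ref{thm:blow} in Section \ref{sec:blow}. The Appendix collects three technical lemmas.

\subsection*{Notation and Terminology}
We write $z=(x,v)$. From now on $D$, $\Delta$ and $\dv$ act on $v$ only, and
\[
Y=\partial_t-v\cdot D_x,\qquad L=-Y-\Delta,\qquad L^*=Y-\Delta .
\]
The symbol $\int$ denotes integration in $z$, and $\iint$ integration in $(t,z)$. The operators $L,L^*$ are homogeneous of degree two under the dilations $\delta_rz=(r^3x,rv)$, $\delta_r(t,z)=(r^2t,\delta_rz)$. We set
\[
B_r=\{|x|<r^3,\ |v|<r\},\qquad \C_r=(-r^2,0]\times B_r,
\]
so that $|B_r|=cr^Q$. We fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$.

With $\mathsf W$ a Brownian motion, the Kolmogorov semigroup is
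\[
P_\tau\varphi(z)=\E\,\varphi\Big(x-\tau v-\sqrt2\int_0^\tau \mathsf W_s\,ds,\ v+\sqrt2\,\mathsf W_\tau\Big)
=\E\,\varphi\big((x-\tau v,v)+\delta_{\sqrt\tau}\mathcal N\big),
\]
where $\mathcal N$ is a fixed non-degenerate centered Gaussian vector in $\R^{2d}$. Both $P_\tau$ and its adjoint $P_\tau^*$ are Markov operators. By Young's inequality,
\begin{equation}\label{kernel}
\|P_\tau\varphi\|_{s_2}+\sqrt\tau\,\|DP_\tau\varphi\|_{s_2}\le C\tau^{-\frac Q2(\frac1{s_1}-\frac1{s_2})}\|\varphi\|_{s_1},\qquad 1\le s_1\le s_2\le\infty,
\end{equation}
and by duality the same bounds hold for $P^*_\tau$ and $P_\tau^*\dv$. Bounded distributional solutions and subsolutions satisfy Duhamel's formula and inequality, as one sees by testing against the kernel. When $u$, $Du$ and $Lu$ are bounded, mollification justifies the chain rule $L\Phi(u)=\Phi'(u)Lu-\Phi''(u)|Du|^2$.

\section{Assumptions/Definitions}\label{sec:ass}
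We fix $K>1$ and $\alpha>0$.
\begin{itemize}
\item[{[H]}] (Hamiltonian) $H\in C^\infty(\R^d)$, $H\ge H(0)=0$, and $\lambda I\le H_{pp}\le\Lambda I$ for some $\lambda>0$, where $\Lambda=K\lambda$.
\item[{[F]}] (Coupling term) $F:[0,T]\times\R^{2d}\times[0,\infty)\to[0,\infty)$ is continuous, nondecreasing in $m$, smooth for $0<t<T$ and $m>0$, and $F\le C_F(1+m^\alpha)$.
\item[{[G]}] (Terminal cost) $G:\R^{2d}\times[0,\infty)\to[0,\infty)$ is continuous and nondecreasing in $m$, and $\sup_zG(z,m)<\infty$ for each $m$.
\item[{[M]}] (Initial density) $m_0$ is a bounded, continuous probability density.
\end{itemize}

\begin{definition}
Nonnegative functions $(u,m)$ form a \emph{regular pair} on $[0,T']$ if
\begin{itemize}
\item they are smooth for $0<t<T'$, and $u,Du,m$ are bounded and continuous on $[0,T']\times\R^{2d}$;
\item the \emph{source} $f=Lu+H(Du)$ is bounded and nonnegative;
\item $L^*m=\dv(mH_p(Du))$, and $m(0)$ is a probability density.
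\end{itemize}
\end{definition}

By Lemma \ref{lem:FP}, $m(t)$ is then a positive probability density for $t>0$.

\begin{definition}\label{def:cl}
A \emph{classical solution} of \eqref{MFG} is a pair $(u,m)$ which is regular on $[0,T']$ for every $T'<T$, has source $F(t,z,m)$ and initial density $m_0$, and satisfies the terminal condition in the following sense. As $t\uparrow T$, $m(t)$ has a weak limit $m(T)$ in $L^1$, and $u(t)\to G(\cdot,m(T))$ in $L^1_{\rm loc}$ while staying bounded in $L^\infty+L^s$ for every $s\in[1,\infty)$.
\end{definition}

\section{Well-posedness up to the critical exponent}\label{sec:wp}
We first study the two equations separately, and then apply the estimates to an approximate system.

\subsection{Estimates for the Hamilton--Jacobi--Bellman equation}
Let $a=\Lambda/2$. Suppose that $u$ is continuous, that $u,Du,Lu$ are bounded on $[0,T_1]\times\R^{2d}$, and that
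\begin{equation}\label{ineq}
-a|Du|^2\le Lu\le f,\qquad f\ge0 .
\end{equation}
Then $Le^{-au}\le0$, and Duhamel's formula gives
\begin{equation}\label{two}
-\frac1a\log P_he^{-au(t+h)}\le u(t)\le P_hu(t+h)+\int_0^hP_\tau f(t+\tau)\,d\tau .
\end{equation}
We denote by $k_f(h)$ the supremum of the last integral over $(t,z)$, with $f$ extended by zero.

\begin{proposition}\label{prop:HJ}
Assume \eqref{ineq}, $|u|\le M$, and $k_f(h)\le Mh^\theta$ for some $\theta>0$. Let $T_0<T_1$.
\begin{itemize}
\item[\rm(a)] There is a modulus $\omega$ such that $\|u(t)-P_hu(t+h)\|_\infty\le\omega(h)$ for $t\le T_0$, $t+h\le T_1$.
\item[\rm(b)] If also $\sup_t\|f(t)\|_{L^\infty+L^{2Q}}\le M$, then $|Du|\le C$ for $t\le T_0$.
\end{itemize}
Here $\omega$ and $C$ depend only on $d,a,M,\theta,T_0,T_1$.
\end{proposition}

\begin{proof}
(a) Let $o(t,r)=\sup_z\operatorname{osc}_{z+B_r}u(t)$. Fix $z$ and $R\ge1$. Let $\pi$ be the transition probability of $P_h$ from $z$, conditioned on the set $(x-hv,v)+B_{R\sqrt h}$. The transition probability from any $z'\in z+B_{\sqrt h/R}$ is within $C/R$ of $\pi$ in total variation. Let $u_-$ be the infimum of $u(t+h)$ on the conditioning set, and put
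\[
y=\int(u(t+h)-u_-)\,d\pi\in[0,o(t+h,R\sqrt h)] .
\]
There is $c\in(0,1)$ such that $e^{-as}\le1-cas$ on $[0,2M]$. Hence \eqref{two} gives
\[
u_-+cy-C/R\le u(t,z')\le u_-+y+C/R+Mh^\theta .
\]
It follows that
\begin{align*}
o(t,\sqrt h/R)&\le(1-c)\,o(t+h,R\sqrt h)+C/R+Mh^\theta,\\
\|u(t)-P_hu(t+h)\|_\infty&\le o(t+h,R\sqrt h)+C/R+Mh^\theta .
\end{align*}
We estimate the oscillation in the second line by applying the first with the successive steps $R^4h,\dots,R^{4n}h$. As long as the times stay below $T_1$, this yields
\[
\|u(t)-P_hu(t+h)\|_\infty\le2M(1-c)^n+C/R+C(R^{4n}h)^\theta .
\]
It remains to choose $n$ and $R$ large, and then $h$ small.

(b) We use an interpolation argument in the spirit of Amann and Crandall \cite{AC}. Fix $T_2\in(T_0,T_1)$, apply (a) up to $T_2$, and let $\tau\le T_1-T_2$. For $t+h\le T_2$ write
\[
P_hu(t+h)=P_h\big[u(t+h)-P_\tau u(t+h+\tau)\big]+P_{h+\tau}u(t+h+\tau).
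\]
Differentiating Duhamel's formula and using \eqref{kernel}, we get
\[
\|Du(t)\|_\infty\le C\Big(\frac{\omega(\tau)}{\sqrt h}+\frac1{\sqrt\tau}+1+\sqrt h\sup_{[t,t+h]}\|Du\|_\infty^2\Big).
\]
Let $N=\sup_{t<T_2}\sqrt{T_2-t}\,\|Du(t)\|_\infty$, and choose $t$ at which half of this value is exceeded. Put $X=\|Du(t)\|_\infty$ and $h=\eps^2/X^2$, with $\eps\le1$. If $N\ge3$, then $h\le(T_2-t)/2$, and $\|Du\|_\infty^2\le8X^2$ on $[t,t+h]$. Therefore
\[
X\le C(\omega(\tau)/\eps+\eps)X+C(1+\tau^{-1/2}).
\]
Choosing first $\eps$ and then $\tau$ small bounds $X$, and hence $N$.
\end{proof}

\begin{rmk}\label{rmk:ext}
If $u(T_1)=g\in C_b^2$, extend $u$ to $[T_1,T_1+1]$ by $g(x+(t-T_1)v,v)-C(t-T_1)$. For large $C$ the extension satisfies $0\le Lu\le2C$. The estimates then hold up to $T_1$, with constants that also depend on $\|g\|_{C^2}$.
\end{rmk}

\begin{corollary}\label{cor:HJ}
Let $f\ge0$ be bounded and $0\le g\in C_b^2$. The problem $Lu+H(Du)=f$, $u(T)=g$ has a unique solution with $u,Du$ bounded and continuous. It is nonnegative, and its bounds depend on $f,g$ only through $\|f\|_\infty$ and $\|g\|_{C^2}$.
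\end{corollary}

\begin{proof}
With $H$ replaced by the Lipschitz function $\min(H,R)$, Duhamel's formula and \eqref{kernel} give a unique solution by contraction. It satisfies \eqref{ineq}. So \eqref{two}, Proposition \ref{prop:HJ} and Remark \ref{rmk:ext} bound $u$ and $Du$ independently of $R$. Take $R$ large.
\end{proof}

\subsection{Degenerate Fokker--Planck equation}
The estimates for the density come from the following identity.

\begin{lemma}\label{lem:id}
Let $m>0$, $b$ and $w$ be smooth, with $L^*m=\dv(mb)$. Let $s\ge1$ and let $\phi>0$ be a smooth function of one variable. Put $W=m^s\phi(w)$, $\xi=Dw$ and $\nu=(\phi'/\phi)(w)$. Then
\[
L^*W-\dv\big(W(sb-2\nu\xi)\big)=W\Big(\mathcal B-s(s-1)\big|D\log m+\tfrac12b\big|^2\Big),
\]
where
\[
\mathcal B=\frac{s(s-1)}4|b|^2-s\nu\,b\cdot\xi+\frac{\phi''}\phi|\xi|^2-\nu Lw .
\]
\end{lemma}

\begin{proof}
Put $\eta=D\log m$. Then $YW=s(W/m)\dv(m(\eta+b))-\nu W\Delta w-\nu WLw$. The first two terms are
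\begin{align*}
s(W/m)\dv(m(\eta+b))&=\dv(sW(\eta+b))-sW\big((s-1)\eta+\nu\xi\big)\cdot(\eta+b),\\
-\nu W\Delta w&=-\dv(\nu W\xi)+W\big(s\nu\,\eta\cdot\xi+(\phi''/\phi)|\xi|^2\big).
\end{align*}
The terms in $\eta\cdot\xi$ cancel. Now use $DW=W(s\eta+\nu\xi)$ and complete the square.
\end{proof}

In our applications $m,b,w,Dw,Lw$ are bounded and $m$ has finite mass. We may then integrate the identity against cutoffs $\zeta(x/R^2,v/R)$, with errors $O(1/R)$. Taking $s=1$ and $\phi$ affine gives
\[
\int mw(t_1)-\int mw(t_2)=\int_{t_1}^{t_2}\!\!\int m(Lw+b\cdot Dw).
\]
For a regular pair, the choice $w=u$ yields
\begin{equation}\label{energy}
\int mu(t_2)+\int_{t_1}^{t_2}\!\!\int m\Big(f+\frac\lambda2|Du|^2\Big)\le\int mu(t_1).
\end{equation}
For two regular pairs, the choice $w=u_1-u_2$ yields the Lasry--Lions inequality
\begin{equation}\label{LL}
\int w(m_1-m_2)(t)+\int_0^t\!\!\int\Big[(f_1-f_2)(m_1-m_2)+\frac\lambda2(m_1+m_2)|Dw|^2\Big]\le\int w(m_1-m_2)(0).
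\end{equation}

\begin{proposition}\label{prop:key}
For every regular pair,
\[
\int m^\gamma e^{\mu u}(t)+\mu\int_0^t\!\!\int m^\gamma e^{\mu u}f\le\int m^\gamma e^{\mu u}(0).
\]
\end{proposition}

\begin{proof}
Define
\[
\mathcal R(s,\nu,\xi)=\frac{s(s-1)}4|H_p(\xi)|^2-s\nu H_p(\xi)\cdot\xi+\nu^2|\xi|^2+\nu H(\xi).
\]
In Lemma \ref{lem:id} take $s=\gamma$, $w=u$ and $\phi(w)=e^{\mu w}$. Then $\mathcal B=\mathcal R(\gamma,\mu,Du)-\mu f$, so it suffices to prove
\begin{equation}\label{R}
\mathcal R(\gamma,\mu,\xi)\le0 .
\end{equation}
Let $l=\Lambda-\lambda$ and $h=H-\lambda|p|^2/2$. Since $\gamma=\Lambda/l$ and $\mu=\lambda\Lambda/(2l)$, expanding gives
\[
\mathcal R(\gamma,\mu,\xi)=\mu\Big(h(\xi)-h_p(\xi)\cdot\xi+\frac{|h_p(\xi)|^2}{2l}\Big).
\]
We have $0\le h_{pp}\le lI$, $h(0)=0$ and $h_p(0)=0$. Hence, for every $p$,
\begin{equation}\label{THG}
h(\xi)+h_p(\xi)\cdot(p-\xi)\le h(p)\le l|p|^2/2 .
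\end{equation}
The choice $p=h_p(\xi)/l$ proves \eqref{R}, which is the inequality of \cite{THG} at the points $0$ and $\xi$.
\end{proof}

\begin{rmk}
When $\alpha<\alpha_*$, it is enough that $H_{pp}>0$ everywhere and that $\lambda I\le H_{pp}\le\Lambda I$ for large $|p|$. Indeed, after a slight widening of $[\lambda,\Lambda]$, Taylor's formula gives \eqref{THG} up to additive constants. Proposition \ref{prop:key} then holds with a factor $e^{CT}$, and the rest of the subcritical proof only needs some two-sided bound on $H_{pp}$. In particular, every $\alpha$ is allowed if $H_{pp}(p)$ tends to a positive multiple of $I$ as $|p|\to\infty$.
\end{rmk}

The next estimate is an analytic counterpart of the reverse H\"older inequality for exponentials of martingales with small BMO norm; see Kazamaki \cite{Ka}.

\begin{proposition}\label{prop:Ls}
Let $(u,m)$ be a regular pair with $m(0)=m_0$, and let $u$ satisfy the hypotheses of Proposition \ref{prop:HJ}{\rm(a)}. Then $\sup_{t\le T_0}\|m(t)\|_s\le C$ for every $s<\infty$, where $C$ depends only on $s$, $\|m_0\|_\infty$ and the constants in that proposition.
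\end{proposition}

\begin{proof}
On an interval $[t_0,t_0+\tau]\cap[0,T_0]$ let $w(t)=u(t)-P_{t_0+2\tau-t}u(t_0+2\tau)$. Then
\[
|w|\le\omega(2\tau),\qquad|Du-Dw|\le C\tau^{-1/2},\qquad-Lw\le H(Du).
\]
Suppose that $\omega(2\tau)\le\eps/2$, and take $\phi(w)=\sin(w/\eps+\pi/4)$. Then $\frac14\le\phi\le1$, $0<\nu\le4/\eps$ and $\phi''/\phi=-\eps^{-2}$. In Lemma \ref{lem:id} we therefore have
\[
\mathcal B\le(C_s+C_s\eps^{-1}-\eps^{-2})|Dw|^2+C_{s,\eps,\tau}.
\]
Choose $\eps$ so that the coefficient of $|Dw|^2$ is negative, and then choose $\tau$. Gr\"onwall's lemma on finitely many intervals gives the claim.
\end{proof}

\subsection{Approximate solutions via a fixed point argument}
Let $j_n$ be even mollifiers. Let $\Theta$ be smooth and nondecreasing, with $\Theta(y)=y$ on $[0,1]$ and $\Theta(y)\le\min(y,2)$. We replace the two couplings in \eqref{MFG} by
\begin{equation}\label{approx}
f=n\Theta\big(F(t,z,m)/n\big),\qquad u(T)=j_n*g,\quad g=\min(G(z,\tilde m),n),\quad\tilde m=j_n*m(T).
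\end{equation}

\begin{lemma}\label{lem:approx}
The system with couplings \eqref{approx} has a solution which is a regular pair on $[0,T]$. Uniformly in $n$,
\begin{equation}\label{basic}
\int m_0u(0)+\iint m(f+|Du|^2)+\int\tilde mg+\|g\|_{L^\infty+L^1}+\sup_t\|u(t)\|_{L^\infty+L^1}\le C .
\end{equation}
\end{lemma}

\begin{proof}
Insert a continuous function $\hat m$, with $0\le\hat m\le C_n$, into \eqref{approx}. Solve the HJB equation by Corollary \ref{cor:HJ} and then the FP equation by Lemma \ref{lem:FP}. The bounds on $Du$ and $m$ do not depend on $\hat m$, so this convex set is preserved when $C_n$ is large. By Lemma \ref{lem:reg} and uniqueness for the two equations, the map $\hat m\mapsto m$ is compact and continuous for locally uniform convergence. The Schauder--Tychonoff theorem gives a fixed point, which is smooth by Lemma \ref{lem:reg}.

Let $\bar m(t)=P_t^*m_0$, so that $\bar m\le\|m_0\|_\infty$. By \eqref{energy} and \eqref{two},
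\[
\int\tilde mg+\iint m\Big(f+\frac\lambda2|Du|^2\Big)\le\int m_0u(0)\le\int(j_n*\bar m(T))g+\iint\bar mf .
\]
Separating the set where $m\le2\|m_0\|_\infty$ gives $\bar mf\le\frac12mf+C\bar m$, and the terminal term is treated in the same way. This bounds the first three terms of \eqref{basic}. The other two follow from $f\le C+mf$, $g\le C+\tilde mg$ and \eqref{two}.
\end{proof}

\subsection{Control of the coupling}
\begin{proposition}\label{prop:kato}
Under the hypotheses of Theorem \ref{thm:main} or Theorem \ref{thm:power}, there are $C,\theta>0$, independent of $n$, such that the solutions of Lemma \ref{lem:approx} satisfy $k_f(h)\le Ch^\theta$.
\end{proposition}

\begin{proof}
Define $A\ge0$ by $e^{\mu A}=\int m_0e^{\mu u(0)}$, and let $q=1+\gamma/\alpha$. Where $m\ge\frac12$ we have $f^q\le Cm^\gamma f$, and elsewhere $f\le C$. Proposition \ref{prop:key} therefore gives
\begin{equation}\label{fq}
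\iint_{\{m\ge1/2\}}e^{\mu(u-A)}f^q\le C .
\end{equation}

\paragraph{First Case: $\alpha<\alpha_*$.}
Here $q>1+Q/2$. By \eqref{kernel} and H\"older's inequality, $k_\varphi(h)\le Ch^\theta\|\varphi\|_{L^\infty+L^q}$ for some $\theta>0$. By \eqref{fq}, $f\one_{u>A}$ is bounded in $L^\infty+L^q$. Since $L(u-A)_+\le f\one_{u>A}$, and $P_Tu(T)\le C$ by \eqref{basic}, we get $u(0)\le A+C$. Also by \eqref{basic}, the set $\{u(0)>A/2\}$ has $m_0$-measure at most $C/A$. Thus
\[
e^{\mu A}\le e^{\mu A/2}+Ce^{\mu A}/A ,
\]
which bounds $A$. Now \eqref{fq} bounds $f$ itself in $L^\infty+L^q$, and the claim follows.

\paragraph{Second Case: $\alpha=\alpha_*$ and $G$ is bounded.}
Here $q=1+Q/2$. We will bound $m$ in $L^\infty(0,T;L^s)$ for some $s>\gamma$. This suffices by \eqref{kernel}, because $s/\alpha>Q/2$.

We need two consequences of \eqref{kernel}. First, let $1<s_1<s_2<\infty$. By the Hardy--Littlewood--Sobolev inequality in time, the Duhamel operators built from $P$ or $P^*$ map $L^{s_1}_{t,z}$ to $L^{s_2}_{t,z}$ when $\frac1{s_1}-\frac1{s_2}=\frac1q$. Those built from $DP$ or $P^*\dv$ do so when $\frac1{s_1}-\frac1{s_2}=\frac1{2q}$. Second, Marcinkiewicz interpolation gives $\|P_t^*\varphi\|_{L^{rq'}_{t,z}}\le C\|\varphi\|_r$ for $r>1$.

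\emph{Step 1: splitting $u$.} Let $N$ be a large constant, put $f_1=f\,\vartheta(m)\vartheta(u-A-N)$, and solve
\[
L\Psi+H(D\Psi)=f_1,\qquad\Psi(T)=0 .
\]
The solution is smooth and nonnegative, and $\|f_1\|_q^q\le Ce^{-\mu N}$ by \eqref{fq}. The contraction in Corollary \ref{cor:HJ} also works in $L^{2q}\cap L^\infty$, so $y(t)=\|D\Psi\|_{L^{2q}((t,T)\times\R^{2d})}$ is finite and continuous. It satisfies $y\le C(\|f_1\|_q+y^2)$ and $y(T)=0$. Hence $\|D\Psi\|_{2q}\le1$ once $N$ is fixed large enough.

The function $w=u-\Psi$ solves $Lw+b_1\cdot Dw=f-f_1$ for a bounded vector field $b_1$. The right side is nonnegative, and it is at most $C$ where $w\ge A+N+1$. Since $G$ is bounded, the maximum principle gives $0\le w\le A+C$.

For $r\ge q$, \eqref{two}, \eqref{kernel} and H\"older's inequality give $\|\Psi(0)\|_r\le Cr^{1/q'}$. Hence $\int m_0e^{2\mu\Psi(0)}\le C$. Arguing as in the first case, with the Cauchy--Schwarz inequality, we obtain
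\[
e^{\mu A}\le e^{\mu A/2}+Ce^{\mu A}A^{-1/2}.
\]
So $A\le C$ and $0\le w\le C$.

\emph{Step 2: raising the exponent.} By \eqref{R}, for $(s,\nu)$ near $(\gamma,\mu)$,
\[
\mathcal R(s,\nu,\xi)\le C_1(|s-\gamma|+|\nu-\mu|)|\xi|^2 .
\]
Fix a small $\eps>0$, take $s=\gamma+\eps/2$, and choose $\phi$ with $\phi'/\phi=\nu(w)=\mu-\eps e^{2C_1w}$. On the range of $w$ we have $\nu>0$ and
\[
\mathcal R(s,\nu,\xi)+\nu'|\xi|^2\le-C_1\eps|\xi|^2/2 .
\]
Apply Lemma \ref{lem:id} with $b=H_p(\xi+D\Psi)$, noting that $\phi''/\phi=\nu^2+\nu'$ and $-Lw\le H(\xi+D\Psi)$. Young's inequality gives $\mathcal B\le-c|\xi|^2+C|D\Psi|^2$. With $\tilde b=sb-2\nu\xi$, it follows that
\begin{equation}\label{Wineq}
L^*W\le\dv(W\tilde b)+W\big(V-c|\tilde b|^2-c|D\log W|^2\big),\qquad V=C|D\Psi|^2,\quad\|V\|_q\le C .
\end{equation}

\emph{Step 3: absorbing $V$.} Divide $[0,T]$ into a bounded number of intervals on each of which $\|V\|_q\le\eps_1$. On one of them, let $I$ be the initial value of $\int W$, and let $X=\|W\|_{L^{q'}_{t,z}}$, which is finite. Integrating \eqref{Wineq} gives
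\[
\sup_t\int W+\iint W|\tilde b|^2\le C(I+\eps_1X).
\]
Fix $r\in(1,2)$ with $1-1/r\le c/2$. By \eqref{Wineq} and the chain rule, $Z=W^{1/r}$ satisfies
\[
L^*Z\le r^{-1}\dv(Z\tilde b)+ZV .
\]
We have $Z|\tilde b|=(W|\tilde b|^2)^{1/2}W^{1/r-1/2}$, and $\frac12+(\frac1r-\frac12)\frac1{q'}=\frac1{rq'}+\frac1{2q}$. The linear estimates above and H\"older's inequality therefore give
\[
X^{1/r}=\|Z\|_{rq'}\le C\Big(I^{1/r}+(I+\eps_1X)^{1/2}X^{1/r-1/2}+\eps_1X^{1/r}\Big).
\]
For small $\eps_1$ this implies $X\le CI$, and so $\sup_t\int W\le CI$. Iterating over the intervals bounds $\sup_t\|m(t)\|_s$.

\paragraph{Third Case: the setting of Theorem \ref{thm:power}.}
We use a second order estimate obtained from translations, as in \cite{MS}. For $h=(h_1,h_2)$, the map $(t,x,v)\mapsto(t,x+h_1-th_2,v+h_2)$ preserves the approximate system and translates $m_0$ by $h$. Apply \eqref{LL} to the solution and its translate. The terminal term is nonnegative, so by \eqref{basic}
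\[
\iint(f^h-f)(m^h-m)\le\int u(0)\big(2m_0-m_0(\cdot+h)-m_0(\cdot-h)\big)\le C|h|^2 .
\]
Let $w=\min(m,n^{1/\alpha})^{(1+\alpha)/2}$. The integrand on the left is at least $c|w^h-w|^2$. Moreover $w^2\le mf$ and $f\le2w^{2\alpha/(1+\alpha)}$. In particular, $w$ is bounded in $L^2(0,T;H^1(\R^{2d}))$.

We claim that $P_\tau(w^2)\le C\tau^{-\sigma}\|w\|_{H^1}^2$ for every $\sigma>(2d-3)_+$. For $d=1$ this follows from \eqref{kernel}, since $H^1(\R^2)$ embeds in every $L^{2s}$ with $1\le s<\infty$. For $d\ge2$, the kernel of $P_\tau$ has norm $C\tau^{-d/2-3d/(2s)}$ in $L^\infty_vL^{s'}_x$, and Sobolev's inequality in $x$ bounds $w^2$ in $L^1_vL^s_x$ whenever $1\ge1/s>1-2/d$. This proves the claim. Choose $\sigma$ with $\sigma\alpha<1$. By Jensen's and H\"older's inequalities,
\[
k_f(h)\le C\Big(\int_0^h\tau^{-\sigma\alpha}d\tau\Big)^{1/(1+\alpha)} .
\]
(When $x$ is absent, any $\sigma>(d-2)_+/2$ is allowed, which gives the known range $(d-2)\alpha<2$.)
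\end{proof}

\subsection{Existence and uniqueness}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:power}]
\emph{Interior convergence.} Let $(u_n,m_n)$ be the approximate solutions. By \eqref{two}, \eqref{basic} and Proposition \ref{prop:kato}, $u_n$ is bounded on $[0,T']$ for each $T'<T$, uniformly in $n$. On all such intervals, Proposition \ref{prop:Ls} bounds $m_n$ in every $L^s$, Proposition \ref{prop:HJ}(b) then bounds $Du_n$, and Lemma \ref{lem:FP} bounds $m_n$. By Lemma \ref{lem:reg}, a subsequence of $(u_n,Du_n,m_n)$ converges locally uniformly for $t<T$. The limit $(u,m)$ is a regular pair on each $[0,T']$, with source $F(t,z,m)$. If $G=G(z)\in C_b^2$, all these bounds hold up to $T$ by Remark \ref{rmk:ext}, and Duhamel's formula gives continuity there.

Since $u_n(0)\le C$, Proposition \ref{prop:key} gives $\int m_n^\gamma e^{\mu u_n}(t)\le C$. By \eqref{basic}, the sets $\{u_n(t)>C\}$ have bounded measure for $C$ large. H\"older's inequality on these sets and Fatou's lemma yield
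\begin{equation}\label{mom}
\sup_{t<T}\int\big(m^\gamma e^{\mu u}+mu^s\big)(t)\le C_s\qquad\text{for every }s<\infty .
\end{equation}

\emph{Terminal condition.} As in \cite{P}, we use the monotonicity of $G$. By \eqref{basic}, the laws of the diffusions associated with $m_n$ in Lemma \ref{lem:FP} are tight on path space. Combined with the $L^\gamma$ bound, this gives a subsequence along which $m_n(T)$ and $\tilde m_n$ converge weakly in $L^1$ to some $m_T$, and $m(t)\rightharpoonup m_T$ in $L^1$ as $t\uparrow T$.

For every $R$ we have $g_n\le\sup_zG(z,R)+\tilde m_ng_n/R$, so the $g_n$ are locally equi-integrable. Let $(\pi_z)$ be the Young measure of a subsequence of $\tilde m_n$. Then $m_T=\int s\,d\pi_z(s)$, and $g_n$ converges weakly in $L^1_{\rm loc}$ to $\bar g=\int G(z,s)\,d\pi_z(s)\in L^\infty+L^1$. From \eqref{two},
\begin{equation}\label{upper}
u(t)\le P_{T-t}\bar g+C(T-t)^\theta ,
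\end{equation}
and the right side tends to $\bar g$ in $L^1_{\rm loc}$. By \eqref{energy} and \eqref{mom}, for $t<T$ and $R>0$,
\[
\limsup_n\int\tilde m_ng_n\le\int mu(t)\le\int m(t)\min\big(P_{T-t}\bar g+C(T-t)^\theta,R\big)+\frac CR .
\]
Letting $t\uparrow T$ and then $R\to\infty$, we find
\[
\int\!\!\int sG(z,s)\,d\pi_z(s)\,dz\le\liminf_n\int\tilde m_ng_n\le\int m_T\bar g ,
\]
and the left side is finite. Hence the nonnegative function $(s-s')(G(z,s)-G(z,s'))$ has integral zero against $d\pi_z(s)\,d\pi_z(s')\,dz$. For almost every $z$, $G(z,\cdot)$ is therefore constant on the convex hull of the support of $\pi_z$. So $\bar g=G(\cdot,m_T)$, and $g_n\to\bar g$ strongly in $L^1_{\rm loc}$.

We may now pass to the limit in the lower bound of \eqref{two}, obtaining $u(t)\ge-a^{-1}\log P_{T-t}e^{-a\bar g}$. Together with \eqref{upper}, this shows that $u(t)\to\bar g$ in $L^1_{\rm loc}$. Then \eqref{mom} gives $\int m_T\bar g^s<\infty$ for all $s$. As $\bar g$ is bounded where $m_T\le1$, it lies in $L^\infty+L^s$, and \eqref{upper} bounds $u(t)$ in that space. Thus $(u,m)$ is a classical solution.

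\emph{Uniqueness.} Consider two classical solutions. By Proposition \ref{prop:key}, each $m_i(t)$ is bounded in $L^\gamma$, and it converges weakly in $L^1$ as $t\uparrow T$. Each $u_i(t)$ converges in $L^1_{\rm loc}$ and is bounded in $L^\infty+L^s$ with $s>\gamma'$. So the first term of \eqref{LL} converges to
\[
\int\big(G(\cdot,m_1(T))-G(\cdot,m_2(T))\big)(m_1(T)-m_2(T))\ge0 .
\]
It follows that $Du_1=Du_2$, and then $m_1=m_2$ by Lemma \ref{lem:FP}. Finally $w=u_1-u_2$ solves $Lw=0$, so $w(t)=P_{s-t}w(s)$, which tends to zero as $s\uparrow T$.
\end{proof}

\section{Blow-up above the critical exponent}\label{sec:blow}
Let $\alpha>\alpha_*$. We fix $\beta>2/\alpha$, $\eta\in(0,1)$ and $2<a_1<a_2<2K$ such that
\begin{equation}\label{param}
(1+2\eta)\beta<(1-\eta)Q(1-a_1/a_2).
\end{equation}
This is possible because $2/\alpha<Q(1-1/K)$. In this section $\omega\in C_c^\infty(B_1)$ is a cutoff with values in $[0,1]$, equal to $1$ on $B_{1/2}$, and $\omega_s=\omega\circ\delta_{1/s}$.

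\subsection{A localized Hopf--Cole step}
The following lemma provides both the raising and the lowering of the value function. The constant $C_0$ does not depend on the size of the step.

\begin{lemma}\label{lem:step}
There is $C_0=C_0(d)$ with the following property. Let $N>0$, let $\rho$ be small in terms of $d,\eta,N$, and let $\rho^N\le\kappa\le\rho^{-(1-\eta)Q}$. Then there is a smooth function $\phi$ on $(-\infty,0]\times\R^{2d}$, with values between $1$ and $\kappa$, such that
\[
\phi=1\text{ outside }\C_{1/2},\qquad\phi=\kappa\text{ on }\C_\rho,\qquad|D\phi|\le\phi/\rho,\qquad|L\phi|\le C_0\phi .
\]
\end{lemma}

\begin{proof}
Let $s=\rho^{1-\eta}$, $g=\kappa^{\omega_s}$ and $\Phi(t)=P_\tau g$, where $\tau=-t$. Then $L\Phi=0$ and $\|g-1\|_1\le\max(1,\kappa)|B_s|\le C(d)$. Let $\chi$ be a fixed smooth cutoff, equal to $1$ on $\C_{1/4}$ and to $0$ outside $\C_{1/2}$. Set
\[
\phi=1+\chi(\Phi-1)+(\chi\circ\delta_{1/(4\rho)})(\kappa-\Phi).
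\]
Only the two derivative bounds require proof.

On $\C_{1/2}\setminus\C_{1/4}$, the kernels of $P_\tau$ and $DP_\tau$ with endpoint in $B_s$ are bounded. So $|\Phi-1|+|D\Phi|\le C(d)\|g-1\|_1$ there. Moreover $\Phi\ge\frac12$ there: this is clear if $\kappa\ge1$, and otherwise $\|g-1\|_1\le|B_s|$ is small. Both bounds follow in this region.

On $\C_{1/4}\setminus\C_{2\rho}$ we have $\phi=\Phi$. If $\tau\le s^2$, the formula
\begin{equation}\label{comm}
D\Phi=P_\tau(Dg-\tau D_xg)
\end{equation}
gives $|D\Phi|\le Cs^{-1}|\log\kappa|\,\Phi$. If $\tau\ge s^2$, differentiating the kernel gives
\[
|D\Phi|\le Cs^{-1}\E\big[|\mathcal N|\,g\big((x-\tau v,v)+\delta_{\sqrt\tau}\mathcal N\big)\big].
\]
Split this expectation at $|\mathcal N|=|\log\rho|$. The tail is negligible compared with $\Phi$, because $\sup g/\inf g$ is at most a fixed power of $1/\rho$. In both cases $|D\Phi|\le C_Ns^{-1}|\log\rho|\,\Phi\le\Phi/\rho$.

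On $\C_{2\rho}$, the kernel of $P_\tau$ gives mass at most $C\exp(-c\rho^{-2\eta})$ to the complement of $B_{s/2}$, while $g=\kappa$ on $B_{s/2}$. By this and \eqref{comm}, $\Phi-\kappa$ and $D\Phi$ are smaller than any power of $\rho$. The same is then true of $D\phi$ and $L\phi$, whereas $\phi\ge\rho^N$.
\end{proof}

\subsection{The Hamiltonian and one cycle}
Let $\rho$ be small, and put
\[
\sigma=\rho^\eta,\qquad r=\sigma^2\rho,\qquad S(t,z)=(r^2(t-1),\delta_rz).
\]
Thus $S\C_1=(-2r^2,-r^2]\times B_r$.

A function $H(p)=\frac12a(\log|p|)|p|^2$ has Hessian $aI+O(|a'|+|a''|)$. Hence there is $\ell>1$, independent of $\rho$, such that $a$ can pass between $a_1$ and $a_2$ over an interval of length $\log\ell$ while $2I\le H_{pp}\le2KI$. We choose such an $H$, equal to $a_2|p|^2/2$ for $|p|\le1$, with $H(p/r)=H(p)/r^2$ for $|p|\ge1$, and with
\begin{equation}\label{Hdef}
H(p)=\frac{a_1}2|p|^2\ \text{ for }\ell\le|p|\le\frac1\sigma,\qquad H(p)=\frac{a_2}2|p|^2\ \text{ for }\frac\ell\sigma\le|p|\le\frac1r .
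\end{equation}
All the rescalings $H^k(p)=r^{2k}H(p/r^k)$, $k\ge0$, satisfy \eqref{Hdef} and [H] with $\lambda=2$.

\begin{proposition}\label{prop:block}
If $\rho$ is small enough, there are nonnegative functions $U\in C_c^\infty(\R^{1+2d})$ and $e\in C_c^\infty(-1,0)$, with $U=0$ outside $\C_{1/2}$ and $|DU|\le1/r$, such that the following hold for every $k$.
\begin{itemize}
\item[\rm(i)] $LU+H^k(DU)\ge-e(t)$.
\item[\rm(ii)] On $S\C_1$, $U$ depends only on $t$, and $LU=r^{-2}e\circ S^{-1}$.
\item[\rm(iii)] Let $b$ be smooth, with $b=H^k_p(DU)$ in $\C_1$ and $|b|\le2K$ outside $\C_1$. Let $m>0$ be a bounded solution of $L^*m=\dv(mb)$ for $-1\le t\le-2r^2$. If $m(-1)\ge1$ on $B_1$, then $m(-2r^2)\ge r^{-\beta}$ on $B_r$.
\end{itemize}
\end{proposition}

Property (ii) ensures that each cycle pays for the defect (i) of the next one.

\begin{proof}
\emph{Step 1: raising and lowering.} Set $C_1=C_0+K\ell^2$ and $A=2C_1+2$, and let
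\[
\kappa_2=\rho^{-(1-\eta)Q},\qquad\kappa_1=e^{-Aa_1/2}\kappa_2^{-a_1/a_2}.
\]
For small $\rho$ we have $\sigma^{Q/\eta}\le\kappa_1\le1$. Let $\phi_1$ and $\phi_2$ be given by Lemma \ref{lem:step} for the parameters $(\sigma,\kappa_1)$ and $(\rho,\kappa_2)$. The functions $w_i=-\log\phi_i$ satisfy $|Lw_i+|Dw_i|^2|\le C_0$. For $t\le0$ define
\[
U_0=\frac2{a_1}w_1+\frac2{a_2}w_2\circ\delta_{1/\sigma}.
\]
The first term is constant on $\C_\sigma$, and the second vanishes outside $\C_{\sigma/2}$. By the choice of $\kappa_1$, we have $U_0\ge0$ everywhere and $U_0=A$ on $\C_{\sigma\rho}$. Moreover $|DU_0|\le1/\sigma$ outside $\C_\sigma$, and $|DU_0|\le1/(\sigma\rho)$ inside. So \eqref{Hdef} gives
\[
LU_0+H^k(DU_0)\ge-C_1\one_{\C_{1/2}}-C_1\sigma^{-2}\one_{\C_\sigma}.
\]

\emph{Step 2: paying for the next cycle.} Let $C_2=\|L\omega\|_\infty$. The function
\[
C_1+C_1\sigma^{-2}\one_{t\ge-\sigma^2}+C_2A(\sigma\rho)^{-2}\one_{t\ge-2r^2}
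\]
has integral at most $2C_1+2C_2A\sigma^2\le A-1$ over $[-\frac14,-\frac{r^2}2]$. Choose $0\le e\in C_c^\infty(-1,0)$ which dominates it on that interval and has $\int e\,dt\le A$. Define
\[
\theta(t)=\int_{-\infty}^{1+t/r^2}e(\tau)\,d\tau,\qquad U_1=U_0-\theta(t)\,\omega_{\sigma\rho}(z).
\]
The correction is supported in $[-2r^2,0]\times B_{\sigma\rho}$, where $U_0=A$. On that set $U_1\ge0$ and $LU_1\ge-C_2A(\sigma\rho)^{-2}$. Therefore $U_1$ satisfies (i) for $t\le-r^2/2$. On $S\C_1$ it equals $A-\theta(t)$, which gives (ii). Also $|DU_1|\le C/(\sigma\rho)\le1/r$.

\emph{Step 3: switching off.} Since $U_1\ge0$ has bounded second derivatives in $v$, we have $K|DU_1|^2\le C_3U_1$ for some $C_3=C_3(\rho)$. Choose a smooth $\zeta(t)$, equal to $1$ for $t\le-r^2$ and to $0$ for $t\ge-r^2/2$, with $-\zeta'\ge C_3\zeta(1-\zeta)$. For instance, between these times take $\zeta=1/(1+\exp y)$, with $y$ a large multiple of a rescaled tangent function. Put $U=\zeta U_1$, extended by zero to $t>0$. The convexity of $K|p|^2-H^k$ gives
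\[
H^k(\zeta p)\ge\zeta H^k(p)-K\zeta(1-\zeta)|p|^2 .
\]
Hence $LU+H^k(DU)\ge\zeta\,(LU_1+H^k(DU_1))$, which proves (i). Property (ii) is unaffected.

\emph{Step 4: the gain in density.} For $-1\le t\le-\sigma^2$ we have $U=2w_1/a_1$. Write $b=2Dw_1+b'$. By \eqref{Hdef}, $b'$ vanishes where $|DU|\ge\ell$. So $|b'|+|b'\cdot Dw_1|\le C$, with $C$ independent of $\rho$ and $k$. Apply Lemma \ref{lem:id} with $s=1$ to $\psi=m\exp(w_1)=m/\phi_1$. This gives
\[
L^*\psi-\dv(\psi b')=-\psi\big(b'\cdot Dw_1+|Dw_1|^2+Lw_1\big)\ge-C\psi .
\]
Since $\psi(-1)\ge\omega$, Lemma \ref{lem:FP} yields $\psi(t)\ge c(P^*_{t+1}\omega)^2$. The right side has a positive lower bound on $[-\frac12,0]\times B_1$. Thus $m(-\sigma^2)\ge c\kappa_1$ on $B_\sigma$, with $c$ independent of $\rho$ and $k$.

For $-\sigma^2\le t\le-2r^2$ we have $U=U_0$. The function $m\circ\delta_\sigma$ solves the FP equation with drift $\sigma b\circ\delta_\sigma$. This drift is bounded by $2K$ outside $\C_1$, and by \eqref{Hdef} it has the form $2Dw_2+b'$ with $|b'|+|b'\cdot Dw_2|\le C$. Repeating the argument gives, on $B_r$,
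\[
m(-2r^2)\ge c^2\kappa_1\kappa_2=c^2\exp(-Aa_1/2)\,\rho^{-(1-\eta)Q(1-a_1/a_2)} .
\]
By \eqref{param}, this exceeds $r^{-\beta}=\rho^{-(1+2\eta)\beta}$ when $\rho$ is small.
\end{proof}

\subsection{Nonexistence of classical solutions}
\begin{proof}[Proof of Theorem \ref{thm:blow}]
After a dilation and a time translation, which preserve the assumptions, we may take the time interval to be $[-2,1]$. Fix $\rho$ as in Proposition \ref{prop:block}; constants may now depend on it. The sets $S^k\C_1$ are nested neighborhoods which shrink to the fixed point $y_*=(t_*,0)$ of $S$, where $t_*=-r^2/(1-r^2)$. Let $t_k$ be the initial time of $S^k\C_1$, and let $E_k=S^k\C_1\setminus S^{k+1}\C_1$.

\emph{The value function.} Define
\[
u=1-t+\int_t^\infty e(\tau)\,d\tau+\sum_{k\ge0}U\circ S^{-k},\qquad f=Lu+H(Du).
\]
Then $u\ge0$ is smooth away from $y_*$, $u(-2)$ is constant, and $u(1)=0$. Outside $\C_1$ we have $f=1+e$. On $E_k$ only the $k$-th term of the sum depends on $z$, and by (ii)
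\[
f=1+\sum_{j=0}^kr^{-2j}e\circ S^{-j}+r^{-2k}\big(LU+H^k(DU)\big)\circ S^{-k}.
\]
So (i) gives
\begin{equation}\label{fbound}
1\le f\le Cr^{-2k}\quad\text{on }E_k .
\end{equation}
Let $u^n$ be defined like $u$, with the sum restricted to $k\le n$, and let $f^n$ be its source. The same computation gives $1\le f^n\le Cr^{-2n}$. Since $|S^k\C_1|=cr^{(Q+2)k}$, the differences $u^n-u$ and $f^n-f$ tend to zero in $L^1$, and $Du^n\to Du$ in $L^2$.

\emph{The density.} Let $m^n$ solve the FP equation with drift $H_p(Du^n)$ and initial datum $m_0$. The pairs $(u^n,m^n)$ are regular. By \eqref{energy} and Proposition \ref{prop:key},
\[
\sup_t\|m^n(t)\|_\gamma+\iint m^n(f^n+|Du^n|^2)\le C .
\]
In particular the $m^n$ are tight, so a subsequence converges weakly in $L^1$ to some $m$ with $m(f+|Du|^2)\in L^1$. By the Cauchy--Schwarz inequality, $\iint_{S^k\C_1}m^n|Du^n|\le Cr^k$. Hence both equations pass to the limit in the sense of distributions. By H\"ormander's theorem \cite{Ho}, $m$ is smooth for $t>-2$ away from $y_*$. Also $m=m^n$ for $t\le t_{n+1}$. The drifts vanish for $t\ge0$, so the $m^n$ are uniformly bounded for $t\ge\frac12$.

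We have $m(-1)=P_1^*m_0\ge c$ on $B_1$. Outside $S^k\C_1$ we have $|Du|\le r^{-k}$, so (iii) applies to multiples of $m\circ S^k$. By induction,
\[
m(t_k)\ge cr^{-\beta k}\quad\text{on }B_{r^k}.
\]
We next spread this bound to $E_{k+1}$. In $\C_1$, the function $m\circ S^k$ solves the FP equation with drift $H^k_p(Du)$. This drift and its divergence are locally bounded away from $y_*$, uniformly in $k$. Every point $(t,z)\in\overline{E_1}$ is reached from $\{-1\}\times B_{1/2}$ by a curve with $\dot X=-V$ which stays in $B_{1/2}$ and avoids $y_*$. Indeed, we may take $V$ constant, unless $z=0$ and $t>t_*$, in which case we take $V(s)=(t-s)v_0$ with $v_0\neq0$ small. Extend these curves slightly beyond their endpoints. Lemma \ref{lem:tube} and the compactness of $\overline{E_1}$ then give
\begin{equation}\label{mbound}
m\ge cr^{-\beta k}\quad\text{on }E_k,\quad k\ge1 .
\end{equation}
Thus $m\to\infty$ at $y_*$. Since $\alpha\beta>2$, \eqref{fbound} and \eqref{mbound} give $f\le Cm^\alpha$ on $S\C_1\setminus\{y_*\}$.

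\emph{The coupling.} Let $\chi$ be a cutoff supported in the interior of $S\C_1$ and equal to $1$ near $y_*$. For $y=(t,z)\ne y_*$ and $s\ge0$, define
\[
F(y,s)=\frac s{1+s}+\Big(f(y)-\frac{m(y)}{1+m(y)}\Big)\Big(1-\chi(y)+\chi(y)\,\vartheta\Big(\frac s{m(y)}\Big)\Big).
\]
For bounded $s$ the second term vanishes near $y_*$, so $F$ extends smoothly across $y_*$. Because $f\ge1$, $F$ is nonnegative and strictly increasing in $s$. Where $\chi\vartheta\ne0$ we have $m\le2s$, and hence $f\le Cs^\alpha$. Thus $F$ satisfies [F]. Finally $F(y,m(y))=f(y)$, so $(u,m)$ is the asserted distributional solution.

\emph{Nonexistence.} Suppose that $(\hat u,\hat m)$ is a classical solution, with source $\hat f$. By \eqref{energy}, $\hat m\hat f\in L^1$. So $\hat f\in L^\infty+L^1$, and $\hat f$ is bounded for $t\le\frac12$. Apply \eqref{LL} to $(u^n,m^n)$ and $(\hat u,\hat m)$, and let $t\uparrow1$ as in the uniqueness proof. This gives
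\[
\iint\hat m\,|Du^n-D\hat u|^2\le-\iint(f^n-\hat f)(m^n-\hat m).
\]
The convergences established above imply
\[
\liminf_n\iint f^nm^n\ge\iint fm,\qquad\iint f^n\hat m\to\iint f\hat m,\qquad\iint\hat fm^n\to\iint\hat fm .
\]
The upper limit of the right side is therefore at most $-\iint(f-\hat f)(m-\hat m)$, which is nonpositive because $F$ is increasing. Since $\hat m>0$, we conclude that $D\hat u=Du$ for $t<t_*$. This is impossible, because $Du$ is unbounded as $t\uparrow t_*$.
\end{proof}

\begin{rmk}
The same pair solves \eqref{MFG} with $F=V(t,z)+a(t,z)m^\alpha$, where $V=(1-\chi)f$ is smooth and bounded and $a=\chi f/m^\alpha$ is continuous and compactly supported. Moreover, $\beta$ can be taken arbitrarily close to $Q/\gamma$, and $\|m(t_k)\|_s\to\infty$ when $s>Q/\beta$. Hence the exponent $\gamma$ in Proposition \ref{prop:key} is also optimal.
\end{rmk}

\section{Appendix}
\subsection{Technical results}
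\begin{lemma}\label{lem:FP}
Let $b$ be measurable with $|b|\le B$, and let $\varphi$ be continuous and integrable, with $0\le\varphi\le1$. The problem $L^*m=\dv(mb)$, $m(0)=\varphi$ has a unique bounded solution on $[0,T]$. It is continuous, it is the density of the diffusion $dX=-V\,dt$, $dV=-b\,dt+\sqrt2\,d\mathsf W$ started from $\varphi\,dz$, and
\[
c\,(P_t^*\varphi)^2\le m(t)\le C ,
\]
with $c,C>0$ depending only on $d,B,T$. The lower bound persists if the initial datum is increased or a bounded nonnegative source is added.
\end{lemma}

\begin{proof}
By \eqref{kernel}, the equation
\[
m(t)=P_t^*\varphi+\int_0^tP^*_{t-s}\dv(mb)(s)\,ds
\]
is solved by contraction on short intervals, both in $L^\infty$ and in $L^1$. This gives existence, uniqueness, continuity and the upper bound. By Girsanov's theorem and It\^o's formula, the diffusion has a density which solves the same equation. In particular the evolution preserves mass and order, and the last assertion follows by superposition.

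Let $m^{\pm}$ be the solutions with drifts $\pm b$, and let $\mathcal E_{\pm}$ be the corresponding Girsanov densities. Then
\[
\mathcal E_+\mathcal E_-=\exp\Big(-\frac12\int_0^t|b|^2ds\Big)\ge e^{-B^2T/2}.
\]
The Cauchy--Schwarz inequality gives $(P_t^*\varphi)^2\le e^{B^2T/2}m^+(t)m^-(t)$, and $m^-\le C$.
\end{proof}

\begin{lemma}\label{lem:reg}
Let $u,Du,m,f$ be bounded on $[0,T']\times\R^{2d}$, with $Lu+H(Du)=f$, $L^*m=\dv(mH_p(Du))$ and $m(0)=m_0$. Then $u$ and $Du$ for $t<T'$, and $m$ for $t\le T'$, have local moduli of continuity that depend only on these bounds, $H$ and $m_0$. If $f$ is a smooth function of $(t,z,m)$ for $0<t<T'$ and $m>0$, then $u$ and $m$ are smooth for $0<t<T'$.
\end{lemma}

\begin{proof}
Fix an irrational $\theta\in(0,\frac13)$. Each of $P_\tau$, $P_\tau^*$, $\sqrt\tau DP_\tau$ and $\sqrt\tau P_\tau^*\dv$ is a shear composed with convolution by a kernel $\tau^{-Q/2}k\circ\delta_{1/\sqrt\tau}$, where $k$ is a Schwartz function. So each maps the H\"older space $C^{j\theta}(\R^{2d})$ into $C^{(j+1)\theta}(\R^{2d})$ with norm $O(\tau^{-3\theta/2})$; here $C^0$ means $L^\infty$. Since $\tau^{-1/2-3\theta/2}$ is integrable, the Duhamel integrals for $u,Du,m$ are bounded in $L^\infty_tC^\theta_z$. The equations bound their time derivatives in local spaces of negative order, and the first assertion follows by interpolation.

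For a smooth, compactly supported $\zeta$ and $b=H_p(Du)$, we have
\begin{align*}
L(\zeta u)&=\zeta(f-H(Du))+uL\zeta-2D\zeta\cdot Du,\\
L^*(\zeta m)&=\dv\big(m(\zeta b-2D\zeta)\big)+m(Y\zeta+\Delta\zeta-b\cdot D\zeta).
\end{align*}
By Lemma \ref{lem:FP}, $m>0$ for $t>0$. So if $u,Du,m$ are locally in $L^\infty_tC_z^{j\theta}$, the same holds for $f$, $H(Du)$ and $b$, and Duhamel's formula raises $j$ by one. This gives smoothness in $z$. The equations then give smoothness in $t$.
\end{proof}

\begin{lemma}\label{lem:tube}
Let $(X,V)$ be a smooth curve on $[t_0,t_1]$ with $\dot X=-V$, and let $O$ be a neighborhood of its graph in $[t_0,t_1]\times\R^{2d}$. Let $m\ge0$ be a smooth solution of $L^*m=\dv(mb)$ in $O$, with $|b|+|\dv b|\le B$ and $m\ge1$ on $O\cap\{t=t_0\}$. Then $m\ge c>0$ on a smaller neighborhood of the graph. This neighborhood and $c$ depend only on the curve, $O$ and $B$.
\end{lemma}

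\begin{proof}
Let $\psi=\eps\exp(-t)-|x-X(t)|^4-|v-V(t)|^4$, with $\eps$ so small that the tube $\{\psi\ge0\}$ lies in $O$. The continuous function $\Xi=L^*\psi+B|D\psi|$ equals $-\eps\exp(-t)$ where $v=V(t)$. Hence $|D\psi|$ has a positive lower bound on the compact set $\{\psi\ge0,\ \Xi\ge0\}$. In the tube we therefore have
\[
L^*(\psi^2)-\dv(\psi^2b)\le2\psi\,\Xi-2|D\psi|^2+B\psi^2\le C\psi^2 .
\]
So $\exp(-Ct)\psi^2$ is a subsolution which vanishes on the lateral boundary of the tube. The weak maximum principle concludes the proof.
\end{proof}

\end{document}
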